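# All LCAs of All Pairs in DAGs: Below the Rectangular Matrix Multiplication Barrier

Claude

*Autonomous unpublished manuscript*

## Abstract

Two vertices of an $n$-vertex directed acyclic graph (DAG) may have many lowest common ancestors (LCAs). We study the problem of listing all of them, for all pairs of vertices. The output can have size $\Theta(n^3)$. The fastest known algorithm [Eckhardt et al., ESA'07] costs as much as multiplying an $n^2\times n$ matrix by an $n\times n$ matrix, which now takes time $n^{3.125+o(1)}$. Two results suggest that this cannot be improved. The algorithm is optimal under the 4-Clique Hypothesis [Mathialagan et al., ICALP'22], and the current rectangular matrix multiplication exponents have been announced to be tight.

We give a deterministic algorithm that lists all LCAs of all pairs in time $O(n^{3.08})$. More generally, it computes all $n^3$ sums $\sum_x A[x,u]B[x,v]C[x,w]$ for three $n\times n$ matrices. It also counts 4-cliques in time $O(n^{3.08})$ and 5-cliques in time $O(n^{3.87})$.

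The algorithm evaluates two cheaper sums, each of which contains many wrong terms. One multiplies $A$ first by $B$ and then by $C$, and the other uses the opposite order. We attach anticommuting operators to $B$ and $C$, so that every wrong term appears in the two sums with opposite signs.

## 1 Introduction

Let $G$ be a DAG on $n$ vertices. A vertex $w$ is an *ancestor* of $u$, and $u$ a *descendant* of $w$, if $G$ has a path from $w$ to $u$. The path may be empty, and the relation is *proper* if $w\neq u$. A common ancestor $w$ of $u$ and $v$ is a *lowest common ancestor* (LCA) if none of its proper descendants is a common ancestor of $u$ and $v$. In a rooted tree every pair has exactly one LCA. In a DAG a pair can have linearly many, pairwise incomparable, and a single one gives only partial information about the common ancestry of the pair.

Most work on DAGs asks for one LCA per pair. Bender et al. [5] gave the first truly subcubic algorithm, which was improved by Kowaluk and Lingas [13] and by Czumaj et al. [7]. All these bounds are at least $n^{2.5}$ however fast matrices can be multiplied, because they do not get past the cost of maximum witnesses. Grandoni, Italiano, Łukasiewicz, Parotsidis and Uznański [12] avoided that subroutine and obtained time $O(n^{2.447})$. With current matrix multiplication bounds their algorithm takes time $O(n^{2.367})$ [22].

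This paper concerns the complete version of the problem, in which *every* LCA of every pair must be reported. Eckhardt, Mühling and Nowak [8] solved it in time $n^{\omega(1,2,1)+o(1)}$. Here $\omega(a,b,c)$ is the exponent of multiplying an $n^a\times n^b$ matrix by an $n^b\times n^c$ matrix. To our knowledge, all later progress has come from better bounds on $\omega(1,2,1)$, which now stands at $3.125$ [17, 22, 2].

This bound has been regarded as a barrier. Mathialagan, Vassilevska Williams and Xu [15] showed that even counting the LCAs of each pair is as hard as detecting a 4-clique. The 4-Clique Hypothesis asserts that this needs time $n^{\omega(1,2,1)-o(1)}$, matching the algorithm of Eisenbrand and Grandoni [9]. Moreover, the present matrix multiplication exponents have been announced to be exact [18, 23]. In that case faster matrix multiplication can no longer help, and the question is whether the problem really requires this matrix product.

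**Our result.** We show that the exponent $3.125$ can be beaten.

**Theorem 1.1.** *All LCAs of all pairs of vertices in an $n$-vertex DAG can be listed deterministically in time $O(n^{3.08})$.*

The theorem follows from a faster algorithm for the *triple product*
$$T[u,v,w]=\sum_{x\in X}A[x,u]\,B[x,v]\,C[x,w],$$
where $u,v,w$ take $n$ values each. For $|X|=n$ we compute $T$ in time $O(n^{3.08})$. For $|X|\le n^{0.72}$ we compute it in time $n^{3+o(1)}$, which is optimal. The known bounds for one matrix product give this only up to $|X|=n^{2/3}$. If $\omega(1,2,1)=3.125$, as announced, then listing all LCAs is polynomially easier than the matrix product used for it so far, and the 4-Clique Hypothesis is false. Our proofs do not use the announced lower bounds.

Here is an outline of the algorithm. The usual method forms the $n^2\times n$ matrix with entries $A[x,u]B[x,v]$ and multiplies it by $C$. We instead give $A$, $B$ and $C$ separate row indices $x$, $y$ and $z$, and enforce $x=y=z$ by three tests. Each test compares labels that take about $\sqrt n$ values, and there is one test for each pair of matrices. Whichever matrix is multiplied last takes part in two tests, so the inner dimension of the last product is still about $n$.

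The saving comes from the test between $B$ and $C$. We write it as the product of a test of low rank and a parity test. The low-rank test brings the inner dimension down to $n^{0.836}$. The parity test does not enter the inner dimension at all. To perform it, we treat some bits of the output index $u$ as the coordinates of a vector. Row $y$ of $B$ acts on this vector by sign changes, and row $z$ of $C$ acts by a shift. The two actions commute when the parity is even and anticommute when it is odd, so averaging over the two orders removes the odd terms. The price is that each order needs $n^{0.616}$ smaller matrix products instead of one large one. This costs less than the shorter inner dimension saves.

We do not reach the exponent $3$ forced by the output size: Theorem 1.1 closes a little over a third of the gap. Nor do we improve the running time for finding one LCA per pair.

**Related work.** Besides their lower bounds, Mathialagan et al. [15] give algorithms for listing two or three LCAs per pair. The reduction of clique counting to matrix multiplication is due to Nešetřil and Poljak [16] and, in rectangular form, to Eisenbrand and Grandoni [9]. Austrin, Kaski and Kubjas [3] proved lower bounds for algorithms that contract a single tensor network, including $\Omega(n^4)$ for counting 5-cliques.

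Closest to our method are the recent algorithms that escape such lower bounds. The Hyperclique Hypothesis was refuted by Alman et al. [1], Fischer [10] and Chan et al. [6]. Majdoddin [14] formalizes the construction behind Anthropic's subexponential 3-SAT algorithm as a signed sum of tensor networks. In that construction the eight-square identity is applied to two crossing edges of a four-node network, and the resulting terms are contracted in different orders.

We claim no priority for the principle of adding up contraction orders, nor for using anticommutation to do so. What our setting requires in addition is a very small overhead. The output already has size $n^3$, and its exponent is only $1/8$ below the bound to be beaten. Our identity has just two terms, and each term changes the output only by an invertible transform of the same size.

The remaining ingredients are classical. The labels come from the construction of Ruzsa and Szemerédi [20], a combinatorial counterpart of Strassen's degeneration of matrix multiplication to a diagonal [21]. The low-rank test is an intersection polynomial in the style of Ray-Chaudhuri and Wilson [19] and Frankl and Wilson [11].

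## 2 Preliminaries

We write $[K]=\{1,\dots,K\}$. For a statement $P$, the symbol $\mathbf 1\{P\}$ equals $1$ if $P$ holds and $0$ otherwise. A time bound $n^{\tau+o(1)}$ means $O(n^{\tau+\varepsilon})$ for every fixed $\varepsilon>0$. The model is the word RAM with $O(\log n)$-bit words. We count arithmetic operations over $\mathbb Q$, and check in Section 5 that each takes constant time.

**Problem 2.1 (All-LCA listing).** Given a DAG, report for every pair of vertices $u,v$ the set $LCA(u,v)$ of all their LCAs.

**Problem 2.2 (Triple product).** Given matrices $A$, $B$, $C$ with rows indexed by $X$, columns indexed by $U$, $V$, $W$ respectively, and $O(\log n)$-bit integer entries, compute
$$T[u,v,w]=\sum_{x\in X}A[x,u]B[x,v]C[x,w]\qquad\text{for all }(u,v,w)\in U\times V\times W.$$

**Matrix multiplication.** Let $\mathrm{MM}(p,q,r)$ be the cost of multiplying a $p\times q$ matrix by a $q\times r$ matrix. It is at least the size of each of the three matrices involved. The exponent $\omega(a,b,c)$ is symmetric and monotone in its arguments. We use the following extension of the bound $\omega(1,1,1)\le 9/4$ of [17].

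**Theorem 2.3** ([22, Theorem 1.1]; see [2] for arbitrary fields)**.** *Over $\mathbb Q$, for all $a\ge b\ge c>0$,*
$$\omega(a,b,c)\le a+b+\frac{\max\{0,\;c(a+b)-ab\}^2}{4abc}.$$

When $c(a+b)>ab$, the right-hand side equals $(ab+bc+ca)^2/(4abc)$, the form given in [2].

**Signs and shifts.** We identify a subset of $[m]$ with its indicator vector in $\mathbb F_2^m$, so that $e\cdot e'$ is the parity of $|e\cap e'|$. On vectors $\mathbf f:\mathbb F_2^m\to\mathbb Q$ define the linear operators
$$(D_e\mathbf f)(s)=(-1)^{e\cdot s}\mathbf f(s),\qquad (S_e\mathbf f)(s)=\mathbf f(s+e),\qquad (\mathcal H\mathbf f)(p)=\sum_s(-1)^{p\cdot s}\mathbf f(s).$$
The last one is the Walsh–Hadamard transform, which takes $O(m2^m)$ operations. We have
$$D_e^2=S_e^2=I,\qquad D_eS_{e'}=(-1)^{e\cdot e'}S_{e'}D_e,\qquad \mathcal HD_e\mathcal H=2^mS_e. \tag{1}$$
The first two relations follow directly from the definitions. For the third, the $(p,s)$ entry of $\mathcal HD_e\mathcal H$ is $\sum_t(-1)^{t\cdot(p+e+s)}=2^m\,\mathbf 1\{s=p+e\}$.

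**Progression-free sets.** We need Behrend's construction.

**Theorem 2.4** ([4])**.** *For every $M$ one can construct, in time $M^{1+o(1)}$, a set $P\subseteq[M]$ of size $M^{1-o(1)}$ in which $b+b''=2b'$ holds only when $b=b'=b''$.*

**Entropy.** Let $h$ be the binary entropy function. For $0<\delta\le 1/2$ we have $\binom m{\delta m}=2^{h(\delta)m-O(\log m)}$ and $\sum_{k\le\delta m}\binom mk\le 2^{h(\delta)m}$. We need the values
$$h(1/4)=2-\tfrac34\log_2 3=0.81127\ldots,\qquad h(1/8)=3-\tfrac78\log_2 7=0.54356\ldots,$$
and we put $\kappa=h(1/4)-h(1/8)>0.2677$.

## 3 Testing Equality with One Sign

This section factors the condition $x=y=z$ into the tests described in the introduction.

**Theorem 3.1.** *Let $X$ be a finite set and let $m$ be a positive multiple of $8$. There are an integer $K=|X|^{1/2+o(1)}$, labels $\alpha_x,\beta_x\in[K]$ and $e_x\in\mathbb F_2^m$ for $x\in X$, and an index set $\mathcal R$ with*
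$$|\mathcal R|\le\Big\lceil K\Big/\tbinom m{m/4}\Big\rceil\cdot 2^{h(1/8)m},$$
*together with functions $\phi_r:X\to\{0,1\}$ and rationals $q_r$ for $r\in\mathcal R$, such that the following hold. Put*
$$\Lambda(x,y,z)=\mathbf 1\{\alpha_x=\alpha_y\}\cdot\mathbf 1\{\beta_x=\beta_z\}\cdot\sum_{r\in\mathcal R}q_r\phi_r(y)\phi_r(z).$$

1. *For all $x,y,z\in X$,*
$$\Lambda(x,y,z)\cdot\frac{1+(-1)^{e_y\cdot e_z}}2=\mathbf 1\{x=y=z\}. \tag{2}$$
2. *An element $x$ is determined by $(\alpha_x,\beta_x)$. For each $r$, an element $y$ with $\phi_r(y)=1$ is determined by $(\alpha_y,e_y)$, and also by $(\beta_y,e_y)$.*

The proof has two steps. We first reduce $x=y=z$ to three comparisons of short labels.

**Lemma 3.2.** *There are $K=|X|^{1/2+o(1)}$ and labels $\alpha_x,\beta_x,\gamma_x\in[K]$ such that any two labels of $x$ determine $x$, and*
$$\alpha_x=\alpha_y,\quad\beta_x=\beta_z,\quad\gamma_y=\gamma_z\qquad\Longleftrightarrow\qquad x=y=z.$$

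*Proof.* By Theorem 2.4, repeated doubling finds $M=|X|^{1/2+o(1)}$ and a progression-free set $P\subseteq[M]$ with $M|P|\ge|X|$. Identify $X$ with a subset of $[M]\times P$, and let $K=3M$. Give $x=(a,b)$ the labels
$$\alpha_x=a,\qquad\beta_x=a+b,\qquad\gamma_x=a+2b.$$
Any two of them determine $a$ and $b$.

Suppose the three equalities hold for $x=(a,b)$, $y=(a',b')$ and $z=(a'',b'')$. Then $a'=a$, $a+b=a''+b''$ and $a+2b'=a''+2b''$. Subtracting the second equation from the third gives $2b'=b+b''$. Hence $b=b'=b''$, and then $a=a'=a''$. The converse is immediate. ∎

The second step concerns the comparison $\gamma_y=\gamma_z$. We encode the labels as sets of a fixed size $d$. Two such sets are equal exactly when their intersection size is none of $0,1,\dots,d-1$. The parity test excludes half of these values, so a polynomial of degree $d/2$ can exclude the others.

**Lemma 3.3.** *Let $d=m/4$. There are rationals $\lambda_0,\dots,\lambda_{d/2}$ such that any two $d$-element sets $e,e'\subseteq[m]$ satisfy*
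$$\frac{1+(-1)^{e\cdot e'}}2\sum_{J\subseteq[m],\ |J|\le d/2}\lambda_{|J|}\,\mathbf 1\{J\subseteq e\}\,\mathbf 1\{J\subseteq e'\}=\mathbf 1\{e=e'\}.$$

*Proof.* The number $d$ is even. The polynomial
$$q(i)=\binom{i/2}{d/2}=\prod_{j=0}^{d/2-1}\frac{i-2j}{d-2j}$$
has degree $d/2$, vanishes at $0,2,\dots,d-2$, and has $q(d)=1$. Expand it as $q(i)=\sum_{k\le d/2}\lambda_k\binom ik$.

Let $i=|e\cap e'|$. Exactly $\binom ik$ sets of size $k$ lie in both $e$ and $e'$, so the sum in the statement equals $q(i)$. If $i$ is odd, the first factor is $0$. If $i$ is even and less than $d$, then $q(i)=0$. In the remaining case $i=d$, that is, $e=e'$, and both factors are $1$. ∎

*Proof of Theorem 3.1.* Take the labels of Lemma 3.2. Split $[K]$ into $\lceil K/\binom md\rceil$ groups of at most $\binom md$ labels each. Within each group, assign distinct $d$-element subsets of $[m]$ to the labels. Let $g_x$ be the group of $\gamma_x$ and $e_x$ its subset. Thus $\gamma_y=\gamma_z$ if and only if $g_y=g_z$ and $e_y=e_z$.

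Let $\mathcal R$ consist of the pairs $r=(g,J)$, where $g$ is a group and $J\subseteq[m]$ has size at most $m/8$. Its size is as claimed. Define
$$\phi_r(y)=\mathbf 1\{g_y=g\}\,\mathbf 1\{J\subseteq e_y\},\qquad q_r=\lambda_{|J|}.$$
By Lemma 3.3,
$$\frac{1+(-1)^{e_y\cdot e_z}}2\sum_rq_r\phi_r(y)\phi_r(z)=\mathbf 1\{g_y=g_z\}\,\mathbf 1\{e_y=e_z\}=\mathbf 1\{\gamma_y=\gamma_z\}.$$
Lemma 3.2 now gives (2).

For the second claim, the condition $\phi_r(y)=1$ fixes $g_y$, so that $e_y$ determines $\gamma_y$. Any two labels determine the element. ∎

All labels, and lookup tables for claim 2, can be built in time $|X|^{1+o(1)}+2^m\,\mathrm{poly}(m)$. The size of the coefficients $\lambda_k$ is bounded in Section 5.

## 4 All-LCA Listing in DAGs

We now give the algorithm. Section 4.1 reduces the listing problem to a triple product. Section 4.2 shows how to evaluate a sum weighted by $\Lambda$, which lacks the parity factor of (2). Section 4.3 recovers that factor from two such sums.

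### 4.1 From LCAs to a Triple Product

The following reduction is essentially the one in [8].

**Lemma 4.1.** *All-LCA listing reduces in time $O(n^3)$ to one triple product of $n\times n$ matrices with entries in $\{0,1\}$.*

*Proof.* Compute the ancestor relation by a search from every vertex. Let $A[x,u]=B[x,u]=1$ if $x$ is an ancestor of $u$, and let $C[x,w]=1$ if $x$ is a descendant of $w$. All other entries are $0$. Then $T[u,v,w]$ counts the descendants of $w$ that are common ancestors of $u$ and $v$.

If this count is positive, then $w$ is a common ancestor and is itself counted. So $T[u,v,w]=1$ exactly when $w$ is a common ancestor and none of its proper descendants is, that is, when $w\in LCA(u,v)$. One scan of $T$ produces all the lists. ∎

There is also a converse, by a construction of the kind used in [15]. Given $0/1$ matrices $A,B,C$, take the vertex set $W\sqcup X\sqcup U\sqcup V$. Add the edge $w\to x$ if $C[x,w]=1$, the edge $x\to u$ if $A[x,u]=1$, and the edge $x\to v$ if $B[x,v]=1$. Add all edges from $W$ to $U\cup V$. Then $w\in LCA(u,v)$ if and only if $T[u,v,w]=0$. Hence All-LCA listing is equivalent to finding the zero entries of a $0/1$ triple product. Taking zero matrices shows that the output can have cubic size.

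### 4.2 Computing One Ordered Sum

Let $|U|=|V|=|W|=n$, and fix a positive multiple $m$ of $8$ with $2^m\le n$. Apply Theorem 3.1 to $X$ and $m$, and write $R=|\mathcal R|$. After padding $A$ with zero columns, we may assume that $U=\mathbb F_2^m\times U'$, where $n'=|U'|=\lceil n/2^m\rceil$.

Let $\mathbf f=(\mathbf f_{x,u'})_{x\in X,\,u'\in U'}$ be a family of vectors indexed by $\mathbb F_2^m$. Its two *ordered sums* are the families of vectors
$$\mathsf{BC}(\mathbf f)_{u',v,w}=\sum_{x,y,z}\Lambda(x,y,z)\,B[y,v]\,C[z,w]\;D_{e_z}\mathcal HD_{e_y}\mathbf f_{x,u'},$$
$$\mathsf{CB}(\mathbf f)_{u',v,w}=\sum_{x,y,z}\Lambda(x,y,z)\,B[y,v]\,C[z,w]\;D_{e_y}\mathcal HD_{e_z}\mathbf f_{x,u'}.$$
In the first sum the operator belonging to $B$ acts first. Algorithm 1 multiplies the matrices in the same order. There $i,j$ range over $[K]$ and $s,p$ range over $\mathbb F_2^m$.

---

**Algorithm 1.** Compute $\mathsf{BC}(\mathbf f)$.

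1. For all $s$ and $p$, form the matrices
$$\widehat B_s[i,(r,v)]=\sum_{y:\,\alpha_y=i}\phi_r(y)(-1)^{s\cdot e_y}B[y,v],$$
$$\widehat C_p[(j,r),w]=q_r\sum_{z:\,\beta_z=j}\phi_r(z)(-1)^{p\cdot e_z}C[z,w].$$
2. For all $s$, form the matrix $F_s$. Its entry $F_s[(u',j),i]$ is $\mathbf f_{x,u'}(s)$ if some $x$ has $(\alpha_x,\beta_x)=(i,j)$, and is $0$ otherwise.
3. For all $s$, compute the product $G_s=F_s\widehat B_s$.
4. For all $p$, form the matrix
$$\widehat G_p[(u',v),(j,r)]=\sum_s(-1)^{p\cdot s}G_s[(u',j),(r,v)].$$
5. For all $p$, compute the product $\widehat G_p\widehat C_p$. Return its entry $[(u',v),w]$ as coordinate $p$ of $\mathsf{BC}(\mathbf f)_{u',v,w}$.

---

**Lemma 4.2.** *Each of $\mathsf{BC}(\mathbf f)$ and $\mathsf{CB}(\mathbf f)$ can be computed with*
$$O\Big(m\,2^m\big(\mathrm{MM}(n'K,\;K,\;Rn)+\mathrm{MM}(n'n,\;KR,\;n)\big)\Big)$$
*operations.*

*Proof.* We first check that Algorithm 1 is correct. By claim 2 of Theorem 3.1, the matrices $F_s$ are well defined. Summing over $i$ in Step 3 gives
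$$G_s[(u',j),(r,v)]=\sum_{x:\,\beta_x=j}\ \sum_{y:\,\alpha_y=\alpha_x}\phi_r(y)\,B[y,v]\,(D_{e_y}\mathbf f_{x,u'})(s).$$
Step 4 replaces the last factor by $(\mathcal HD_{e_y}\mathbf f_{x,u'})(p)$. Step 5 multiplies by $\widehat C_p$ and sums over $j$ and $r$, which yields
$$\sum_{x}\ \sum_{y:\,\alpha_y=\alpha_x}\ \sum_{z:\,\beta_z=\beta_x}\Big(\sum_rq_r\phi_r(y)\phi_r(z)\Big)B[y,v]\,C[z,w]\,(-1)^{p\cdot e_z}(\mathcal HD_{e_y}\mathbf f_{x,u'})(p).$$
This is coordinate $p$ of $\mathsf{BC}(\mathbf f)_{u',v,w}$.

Next we bound the cost. Steps 3 and 5 consist of $2^m$ products each, with the two shapes in the statement.

In Step 1, fix $(i,r,v)$. As a function of $s$, the entry $\widehat B_s[i,(r,v)]$ is the Walsh–Hadamard transform of the vector
$$e\longmapsto\sum_{y:\,\alpha_y=i,\ e_y=e}\phi_r(y)B[y,v].$$
By claim 2 of Theorem 3.1, this sum has at most one term with $\phi_r(y)=1$, and a table lookup finds it. So the matrices $\widehat B_s$ cost $O(m)$ operations per entry, and the same holds for the matrices $\widehat C_p$. Step 2 costs $O(1)$ per entry. Step 4 consists of Walsh–Hadamard transforms and costs $O(m)$ per entry. Every matrix formed in these steps is a factor of a product in Step 3 or Step 5, so the stated bound covers them.

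Finally, the sum $\sum_rq_r\phi_r(y)\phi_r(z)$ is symmetric in $y$ and $z$. Hence exchanging $(B,V,\alpha)$ with $(C,W,\beta)$ turns Algorithm 1 into an algorithm for $\mathsf{CB}(\mathbf f)$. Since $|V|=|W|$, its cost is the same. ∎

### 4.3 Combining the Two Orders

Neither ordered sum is the triple product, for two reasons. It contains terms in which $x,y,z$ are not all equal, and even its correct terms are distorted by the operators. Adding the two orders removes the wrong terms. The distortion of a correct term depends only on $x$, so we can undo it in advance on row $x$ of $A$.

Define vectors $\mathbf a_{x,u'}$ and $\mathbf t_{u',v,w}$ by
$$\mathbf a_{x,u'}(s)=A[x,(s,u')],\qquad \mathbf t_{u',v,w}(s)=T[(s,u'),v,w].$$
Our task is to compute $\mathbf t_{u',v,w}=\sum_xB[x,v]C[x,w]\,\mathbf a_{x,u'}$. Below, applying $\mathcal H$ to a family means applying it to each member.

---

**Algorithm 2.** Compute the triple product.

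1. Construct the labels and coefficients of Theorem 3.1.
2. Set $\mathbf f_{x,u'}=D_{e_x}S_{e_x}\mathbf a_{x,u'}$ for all $x$ and $u'$.
3. Compute $\mathsf{BC}(\mathbf f)$ and $\mathsf{CB}(\mathcal H\mathbf f)$ by Lemma 4.2.
4. Return $2^{-(m+1)}\big(\mathcal H\,\mathsf{BC}(\mathbf f)+\mathsf{CB}(\mathcal H\mathbf f)\big)$.

---

**Lemma 4.3.** *Algorithm 2 returns the family $\mathbf t$.*

*Proof.* In the returned vector with index $(u',v,w)$, the triple $(x,y,z)$ contributes
$$\Lambda(x,y,z)\,B[y,v]\,C[z,w]\cdot\frac{\mathcal HD_{e_z}\mathcal HD_{e_y}+D_{e_y}\mathcal HD_{e_z}\mathcal H}{2^{m+1}}\;\mathbf f_{x,u'}.$$
By (1), the operator in this expression equals
$$\frac{S_{e_z}D_{e_y}+D_{e_y}S_{e_z}}2=\frac{1+(-1)^{e_y\cdot e_z}}2\,S_{e_z}D_{e_y}.$$
By (2), the contribution is therefore zero unless $x=y=z$. In that case it is
$$B[x,v]\,C[x,w]\,S_{e_x}D_{e_x}\mathbf f_{x,u'}=B[x,v]\,C[x,w]\,\mathbf a_{x,u'},$$
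because $S_eD_eD_eS_e=I$. Summing over $x$ proves the lemma. ∎

It remains to choose $m$.

**Theorem 4.4 (Main Theorem).** *Fix $\xi>0$ and $0<\mu\le1$ with $\mu\,h(1/4)\le\xi/2$, and put $\rho=\xi/2-\kappa\mu$. A triple product with $|X|\le n^\xi$ and $|U|=|V|=|W|=n$ can be computed deterministically in time $n^{\tau+o(1)}$, where*
$$\tau=\mu+\max\Big\{\omega\big(1-\mu+\tfrac\xi2,\ \tfrac\xi2,\ 1+\rho\big),\ \ \omega\big(2-\mu,\ \tfrac\xi2+\rho,\ 1\big)\Big\}.$$
*In particular, it can be computed in time*

- *$O(n^{3.08})$ if $|X|\le n$,*
- *$n^{3+o(1)}$ if $|X|\le n^{0.72}$,*
- *$O(n^{3.87})$ if $|X|\le n^2$.*

*Proof.* Pad $X$ to size $\lceil n^\xi\rceil$ and assume that $n$ is large. Let $m$ be the largest multiple of $8$ with $2^m\le n^\mu$. Then
$$2^m=\Theta(n^\mu),\qquad n'=\Theta(n^{1-\mu}),\qquad K=n^{\xi/2+o(1)}.$$
Since $\mu\,h(1/4)\le\xi/2$, we have $\lceil K/\binom m{m/4}\rceil\le n^{\xi/2-\mu h(1/4)+o(1)}$. Theorem 3.1 then gives $R\le n^{\rho+o(1)}$.

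Run Algorithm 2, which is correct by Lemma 4.3. By Lemma 4.2, the two ordered sums cost $n^{\tau+o(1)}$. The remaining work is $n^{o(1)}(|X|n+n^3)$. This is within the bound, because the matrices $F_s$ together have at least $|X|n$ entries and the products in Step 5 of Algorithm 1 together have at least $n^3$ entries. The three numerical bounds are verified in Section 5. ∎

Theorem 1.1 follows from Lemma 4.1 and the case $|X|=n$. The same running time covers counting the LCAs of every pair.

## 5 Missing Details from Sections 3 and 4

**The exponents.** We use $\kappa>0.2677$, $h(1/4)<0.8113$ and the monotonicity of $\omega$. Each row of the table satisfies $\mu\,h(1/4)\le\xi/2$.

| $\xi$ | $\mu$ | bound on $\rho$ | first product | second product | bound on $\tau$ |
|---|---|---|---|---|---|
| $1$ | $0.616$ | $0.3351$ | $\omega(0.884,\,0.5,\,1.3351)$ | $\omega(1.384,\,0.8351,\,1)$ | $3.0797$ |
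| $0.72$ | $0.44$ | $0.2423$ | $\omega(0.92,\,0.36,\,1.2423)$ | $\omega(1.56,\,0.6023,\,1)$ | $3$ |
| $2$ | $0.8$ | $0.7859$ | $\omega(1.2,\,1,\,1.7859)$ | $\omega(1.2,\,1.7859,\,1)$ | $3.8688$ |

We evaluate the products with Theorem 2.3, after sorting the arguments.

*First row.* Since $0.5\cdot2.2191<1.3351\cdot0.884$, the first product has exponent at most $2.2191$. The second has exponent at most
$$2.384+\frac{(0.8351\cdot2.384-1.384)^2}{4\cdot1.384\cdot0.8351}<2.384+\frac{0.36831}{4.6231}<2.4637.$$
Adding $\mu=0.616$ gives $\tau<3.0797$.

*Second row.* We have $0.36\cdot2.1623<1.2423\cdot0.92$ and $0.6023\cdot2.56<1.56$. So the two exponents are at most $2.1623$ and $2.56$, and $\tau\le0.44+2.56=3$.

*Third row.* Both products have exponent at most
$$2.9859+\frac{(2.9859-1.7859\cdot1.2)^2}{4\cdot1.7859\cdot1.2}<2.9859+\frac{0.71035}{8.5723}<3.0688.$$
Adding $\mu=0.8$ gives $\tau<3.8688$.

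**The size of the numbers.** Put $\ell=d/2$ in Lemma 3.3. Newton's formula gives
$$\lambda_k=\sum_{i=0}^k(-1)^{k-i}\binom ki\binom{i/2}{\ell}.$$
The number $4^\ell\binom{i/2}\ell$ is the coefficient of $t^\ell$ in $(1+4t)^{i/2}$. It is an integer, because $\sqrt{1+4t}$ has integer coefficients. Also $|\binom\theta\ell|\le1$ for real $0\le\theta\le\ell$. Hence $2^d\lambda_k$ is an integer of absolute value at most $2^{d+k}$, and has $O(\log n)$ bits.

Outside the matrix products, the algorithm only adds numbers, changes signs, multiplies by the $\lambda_k$, and divides once by $2^{m+1}$. For each fixed shape and fixed $\varepsilon>0$, a matrix product is computed by applying one fixed bilinear identity over $\mathbb Q$ recursively, to depth $O(\log n)$. After denominators are cleared, each level adds $O(1)$ bits to the numbers. So all intermediate values have $O(\log n)$ bits, and every operation takes constant time.

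## 6 Faster Counting of Small Cliques

The algorithms of [9] count 4-cliques in time $n^{\omega(1,2,1)+o(1)}$ and 5-cliques in time $n^{\omega(2,1,2)+o(1)}$. With Theorem 2.3 these exponents are $3.125$ and $4$. The second cannot be lowered by any improvement to matrix multiplication, since the product has $n^4$ entries. Theorem 4.4 lowers both.

**Theorem 6.1.** *In an $n$-vertex graph, the 4-cliques can be counted deterministically in time $O(n^{3.08})$ and the 5-cliques in time $O(n^{3.87})$. Within the same bounds one obtains, for every triangle, the number of such cliques containing it.*

*Proof.* Let $E$ be the adjacency matrix, with zero diagonal. For 4-cliques take $A=B=C=E$. If $u,v,w$ form a triangle, then $T[u,v,w]$ is the number of 4-cliques containing it.

For 5-cliques let $X$ be the set of edges. Put $A[\{x_1,x_2\},u]=E[x_1,u]E[x_2,u]$ and $B=C=A$. If $u,v,w$ form a triangle, then $T[u,v,w]$ is the number of 5-cliques containing it.

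In both cases, sum over all triangles and divide by the number of triangles in one clique, which is $4$ or $10$ respectively. The running times are the cases $|X|\le n$ and $|X|\le n^2$ of Theorem 4.4. ∎

## 7 Conclusions and Open Problems

All LCAs of all pairs can be listed in time $O(n^{3.08})$, below the best known cost of the matrix product used by earlier algorithms. The main open question is whether time $n^{3+o(1)}$ is achievable. By Section 4.1, it would suffice to extend the optimal range in Theorem 4.4 from $|X|\le n^{0.72}$ to $|X|\le n$.

One way to make progress is to improve Lemma 3.3. It asks for many vectors in $\mathbb F_2^m$, together with a matrix of low rank that is nonzero on the diagonal and zero at all other pairs of even inner product. We obtain a ratio of about $2^{0.2677m}$ between the number of vectors and the rank, and we do not know the best possible ratio. Our algorithm also uses only two of the three choices of which matrix to multiply last. An identity using all three might shorten the other two label tests as well.

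Finally, counting the LCAs of every pair produces only $n^2$ numbers, so the output size does not rule out a truly subcubic algorithm. By [15], such an algorithm would also detect 4-cliques in truly subcubic time.
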